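\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\boxdot$}}{\end{proof}}
\newcommand{\su}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ent}{ent}

\title{Lattices of almost linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1988, F\"uredi and Kahn used projective planes to construct $n$-element lattices of dimension $\Omega(\sqrt n/\log n)$, and conjectured that the largest dimension of an $n$-element lattice has order $\sqrt n$. We show that it is $n^{1-o(1)}$, so the smallest lattice of dimension $d$ has only $d^{1+o(1)}$ elements. Moreover, for every fixed $\eps>0$, dimension $n^{1-\eps}$ is attained by lattices of bounded height.
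\end{abstract}

\section{Introduction}

A finite poset is a \emph{lattice} if any two of its elements have a least upper bound and a greatest lower bound. Its \emph{dimension}, like that of any poset, is the least number of linear extensions whose intersection is the given order.

In the 1980s, F\"uredi and Kahn studied two extremal problems about dimension. The first~\cite{FK86} asks for the largest dimension of a poset whose comparability graph has maximum degree $\Delta$. Groenland, Montgomery, Nenadov, and Sauermann~\cite{GMNS} recently proved that this is $O(\Delta\log\Delta)$, matching a lower bound of Erd\H{o}s, Kierstead, and Trotter~\cite{EKT}.

Our subject is the second problem~\cite{FK88}, which goes back to Sands: what is the least size $f(d)$ of a lattice of dimension at least $d$? For $d\ge3$, the \emph{standard example} of order $d$, formed by the subsets of $\{1,\dots,d\}$ of sizes $1$ and $d-1$, has dimension $d$ and only $2d$ elements. However, any lattice containing it has at least $2^d$ elements. Ganter, Nevermann, Reuter, and Stahl~\cite{GNRS} used partition lattices to show that $f(d)$ is subexponential. F\"uredi and Kahn~\cite{FK88} then showed, using projective planes, that
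\[
f(d)=O(d^2\log^2 d),
\]
and conjectured that $f(d)=\Theta(d^2)$.

They supported the conjecture by nearly proving it for lattices in which, as in a projective plane, chains have at most four elements. This case is governed by the first problem. After the deletion of $O(\sqrt n)$ elements, such a lattice of size $n$ has comparability degree $O(\sqrt n)$, so the bound of~\cite{GMNS} shows that its dimension is $O(\sqrt n\log n)$. We prove that lattices of larger, but still bounded, height behave very differently.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an integer $h$ such that, for all sufficiently large $n$, some lattice with $n$ elements and height at most $h$ has dimension at least $n^{1-\eps}$.
\end{theorem}

Since dimension never exceeds size, Theorem~\ref{thm:main} determines the exponent in the problem of Sands:
\[
f(d)=d^{1+o(1)}.
\]
In particular, the conjecture of F\"uredi and Kahn fails by almost a full factor of $d$. Our constants are very large, and we do not try to estimate the $o(1)$ term.

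The height in Theorem~\ref{thm:main} has to grow as $\eps\to0$. Indeed, a lattice of height $h\ge 3$ contains no standard example of order $h$, and Hodor, Micek, and Trotter~\cite{HMT} proved that posets with this property have dimension $O(n^{\theta})$ for some $\theta=\theta(h)<1$. Theorem~\ref{thm:main} shows that these exponents tend to $1$ even for lattices.

In Section~\ref{sec:prelim} we reduce Theorem~\ref{thm:main} to a Ramsey-type statement about oriented graphs, Theorem~\ref{thm:digraph}, and describe the construction behind it. Section~\ref{sec:proof} contains its proof. Two routine lemmas are proved in the appendix.

\section{Preliminaries and proof overview}\label{sec:prelim}

The \emph{height} of a poset is the largest number of elements in a chain. A \emph{realizer} is a family of linear extensions whose intersection is the poset. An \emph{oriented graph} is a digraph without loops or directed cycles of length two. A set of its vertices is \emph{acyclic} if it spans no directed cycle, and $\alpha(D)$ is the largest size of an acyclic set in the oriented graph $D$.

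Let $D$ have vertex set $V$. We write $\In(v)$ and $\Out(v)$ for the sets of in-neighbours and out-neighbours of $v$. For $J\su V$ we put $\In(J)=\bigcap_{v\in J}\In(v)$, with $\In(\emptyset)=V$. The family
\[
\cL(D)=\{\In(J):J\su V\}
\]
contains $V$ and is closed under intersection, so it is a lattice under inclusion. The next lemma is a form of the usual alternating cycle argument (see~\cite{Trotter}).

\begin{lemma}\label{lem:dim}
Every oriented graph $D$ satisfies $\dim\cL(D)\ge |V(D)|/\alpha(D)$.
\end{lemma}

\begin{proof}
Let $A_v=\In(\Out(v))$, which is the smallest member of $\cL(D)$ containing $v$. Then $A_u\su\In(v)$ if and only if $u\to v$. In particular $A_v\not\su\In(v)$, so, given a realizer, we can assign to each $v$ one of its extensions in which $\In(v)\prec A_v$. If $u\to v$, then $A_u\preceq\In(v)\prec A_v$ in the extension assigned to $v$. Hence the vertices assigned to any one extension form an acyclic set.
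\end{proof}

The difficulty is to make $\alpha(D)$ and $|\cL(D)|$ small at the same time. We will see that a local condition on $D$ suffices. Call a colouring of the arcs of an oriented graph \emph{tame} if it has the following two properties.
\begin{itemize}
\item[(T1)] For a directed path $x\to y\to z$, the ordered pair of colours of its arcs determines whether $x\to z$ is an arc.
\item[(T2)] If all arcs from $\{x,x'\}$ to $\{y,y'\}$ are present and have the same colour $\tau$, then $x$ and $x'$ have the same out-neighbours in colour $\tau$, or $y$ and $y'$ have the same in-neighbours in colour $\tau$.
\end{itemize}
Property (T1) will control the size of our lattice, and (T2) its height.

\begin{theorem}\label{thm:digraph}
For every $\delta>0$ there is an integer $r$ such that, for all sufficiently large $N$, some oriented graph $D$ on $N$ vertices has a tame colouring with at most $r$ colours and satisfies $\alpha(D)\le N^{\delta}$.
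\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:digraph}]
Let $\rho(r)$ be the $r$-colour Ramsey number of the complete graph on four vertices. We first show that if an oriented graph $D$ has an $r$-colouring with property (T2), then $\cL(D)$ has height at most $\rho(r)$.

Suppose that $A_0\supsetneq A_1\supsetneq\dots\supsetneq A_{\rho(r)}$ is a chain in $\cL(D)$. For each $i\ge1$ choose $y_i$ and $x_i$ with $A_i\su\In(y_i)$ and $x_i\in A_{i-1}\setminus\In(y_i)$. Then $x_j\to y_i$ whenever $j>i$. There are four indices, renamed $1,2,3,4$ in increasing order, among which all these arcs have the same colour. Apply (T2) to $\{x_3,x_4\}$ and $\{y_1,y_2\}$. In the first outcome $x_4\to y_3$ gives $x_3\to y_3$, and in the second $x_2\to y_1$ gives $x_2\to y_2$. Both contradict the choice of the $x_i$.

Now let $\delta=\eps/3$, where we may assume $\eps<1$, and take $r$ from Theorem~\ref{thm:digraph}. Put
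\[
k=\lceil\rho(r)/\delta\rceil\qquad\text{and}\qquad N=\big\lfloor n^{1/((1+2\delta)k)}\big\rfloor,
\]
and let $D$ be the oriented graph given by that theorem, with vertex set $V$. By the height bound, each member of $\cL(D)$ equals $\In(J)$ for some $J$ with $|J|<\rho(r)$. So $|\cL(D)|\le N^{\rho(r)}$.

Consider the lexicographic power $D^k$. Its vertex set is $V^k$, and $u\to v$ if $u\neq v$ and $u_i\to v_i$ at the first index $i$ where $u$ and $v$ differ. Colour this arc by $i$ together with the colour of $u_i\to v_i$. This colouring inherits (T2), so $\cL(D^k)$ has height at most $h=\rho(kr)$. The first coordinates of an acyclic set in $D^k$ form an acyclic set in $D$, so $\alpha(D^k)\le\alpha(D)^k$ by induction. As $n$ is large, Lemma~\ref{lem:dim} gives
\[
\dim\cL(D^k)\ge N^{(1-\delta)k}\ge n^{1-3\delta}=n^{1-\eps}.
\]

To count the elements of $\cL(D^k)$, write $V^k=V\times V^{k-1}$. Given $J\su V^k$, let $J_0$ be its set of first coordinates and let $J_v=\{w:(v,w)\in J\}$. Call $v\in J_0$ a \emph{source} if $J_0\setminus\{v\}\su\Out(v)$. Since $D$ is oriented, there is at most one source. If there is none, then $\In(J)=\In(J_0)\times V^{k-1}$. If $v$ is the source, then
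\[
\In(J)=\big(\In(J_0)\times V^{k-1}\big)\cup\big(\{v\}\times\In(J_v)\big).
\]
In this case $\In(J_0)\su\In(v)$, and by (T1) the colour of an arc $x\to v$ determines whether $x\in\In(J_0)$. So, given $v$, there are at most $2^r$ possibilities for $\In(J_0)$. It follows that
\[
|\cL(D^k)|\le|\cL(D)|+2^rN\,|\cL(D^{k-1})|.
\]
Iterating this inequality, we obtain
\[
|\cL(D^k)|\le N^{\rho(r)}(2^rN)^k\le 2^{rk}N^{(1+\delta)k}\le n.
\]
Finally, add elements comparable only to the top and the bottom until there are exactly $n$ elements. The result is a lattice of height at most $h$, and its dimension has not decreased.
\end{proof}

We now outline the proof of Theorem~\ref{thm:digraph}. The easiest way to ensure (T1) is to have no triangles. But then neighbourhoods are independent sets, which forces $\alpha(D)=\Omega(\sqrt N)$ and leads back to the exponent $1/2$. So we need many triangles, all of a predictable kind.

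Our vertices are words indexed by a set $\Omega$. We fix small, independent subsets $S_1,\dots,S_K$ of $\Omega$. Every triple $F$ of indices, called a \emph{key}, partitions the words according to their restriction to $S_F=\bigcup_{t\in F}S_t$. Inside each part we place random blow-ups of a sparse oriented graph. Randomly filling the blocks of a fixed structure is a familiar device in Ramsey theory, used for example in~\cite{Conlon,MV}. Triangles in which two arcs have the same key can be made predictable. The harmful triangles are those with three different keys $F,F',F''$.

In such a triangle, the ends of the arc with key $F$ agree on $S_{F'}\cap S_{F''}$. We could therefore forbid all arcs whose ends agree on one of these intersections, but the words that are constant on a single intersection would then form a huge set spanning almost no arcs. Fortunately, only one of the three sides of a triangle has to rule it out. We will choose a relation $\rhd$ on keys, where $F\rhd F'$ means that $F$ is not responsible for triangles involving $F'$.

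A large set of words may be arranged so that agreement on $S_F$ nearly forces agreement on some sets $S_t\cap S_u$. An entropy argument limits how many such dependencies there can be. Our key lemma, Lemma~\ref{lem:key}, provides a single relation $\rhd$ such that, whatever the dependencies, a positive proportion of the keys are not responsible for any of theirs. These $\Omega(K^3)$ keys supply enough independent randomness for a union bound over all candidate acyclic sets.

We use two results from the literature. The first is due to Anbalagan, Huang, Lovett, Norin, Vetta, and Wu~\cite[Section~4]{AHLNVW}, who derived it from a theorem of Haight~\cite{Haight}. The second is due to Erd\H{o}s~\cite{Erdos}.

\begin{lemma}\label{lem:dominate}
For every $\ell$ there is a finite digraph $H$ with no directed cycle of length $1$, $2$ or $3$, in which every set of at most $\ell$ vertices has a common in-neighbour.
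\end{lemma}

\begin{lemma}\label{lem:box}
For every $a\ge2$ and all sufficiently large $K$, every $3$-uniform hypergraph with $K$ vertices and at least $K^{3-1/a^2}$ edges contains a complete tripartite hypergraph with three parts of size $a$.
\end{lemma}

The next two lemmas are standard, and we prove them in the appendix. The second is a simple instance of the uniformization idea in~\cite{ANSTV}.

\begin{lemma}\label{lem:gadget}
For all sufficiently large $q$ there is an oriented graph $E$ on $\mathbb Z_q$ with $\alpha(E)\le q^{9/10}$ whose underlying graph has no cycle of length $3$ or $4$.
\end{lemma}

\begin{lemma}\label{lem:uniform}
Fix a finite set $\Omega\ne\emptyset$, let $m\to\infty$, and put $M=m^{|\Omega|}$. Every non-empty $Z\su[m]^\Omega$ has a subset $Z_1$ of size at least $|Z|M^{-o(1)}$ with the following property. For $A\su\Omega$, let $\ent(A)$ be the Shannon entropy of the restriction to $A$ of a uniformly random element of $Z_1$, divided by $\log M$. Then the elements of $Z_1$ have at most $M^{\ent(A)+o(1)}$ distinct restrictions to $A$, and each restriction is shared by at most $|Z_1|M^{-\ent(A)+o(1)}$ of them. The $o(1)$ terms are uniform in $Z$.
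\end{lemma}

We write $\ent(A\mid A')=\ent(A\cup A')-\ent(A')$. By the basic properties of entropy, this quantity is monotone and subadditive in $A$, non-increasing in $A'$, and at most $|A|/|\Omega|$.

\paragraph{Notation.} Logarithms are natural, and $[K]=\{1,\dots,K\}$. An \emph{edge} is a subset of $[K]$ of size one or two, and an edge of size one is a \emph{loop}. A \emph{graph} on $[K]$ is a set of edges. A \emph{matching} is a set of pairwise disjoint edges, and a \emph{cover} of a graph is a subset of $[K]$ meeting all its edges, loops included. A \emph{key} is a subset of $[K]$ of size three.

\section{Proof of Theorem~\ref{thm:digraph}}\label{sec:proof}

Let $a\ge2$ be an integer, and put $b=a^3$ and $B=4b$. A \emph{profile} $\Lambda$ assigns a graph $\Lambda(F)$ on $[K]$ to each key $F$, subject to the following condition: for every $R\su[K]$ with $|R|\le 3a$, the union of the graphs $\Lambda(F)$ with $F\su R$ has no matching of size $b$. Given a relation $\rhd$ on keys, a set $C\su[K]$ is \emph{safe} for a key $F$ if $F\rhd F'$ for every key $F'\su C$ other than $F$.

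\begin{lemma}\label{lem:key}
For every $a\ge2$ there is $c>0$ such that, for all sufficiently large $K$, some relation $\rhd$ on keys has the following properties.
\begin{itemize}
\item[(i)] Any three distinct keys can be named $F,F',F''$ so that neither $F\rhd F'$ nor $F\rhd F''$.
\item[(ii)] For every profile $\Lambda$ there is a family $\cF$ of at least $cK^3$ keys such that, for each $F\in\cF$, the graph $\Lambda(F)$ has a cover $C_F$ of size at most $B$ that is safe for $F$ and contains no key in $\cF\setminus\{F\}$.
\end{itemize}
\end{lemma}

The relation will be random. There are too many profiles for a union bound, so we first show that a short list of assignments supplies covers for all of them. For this we adapt the disambiguation algorithm of Alon, Hanneke, Holzman, and Moran~\cite{AHHM}, whose potential function is the number of shattered sets. Variants for lists and for many labels appear in~\cite{CP,HRSS}.

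\begin{proof}[Proof of Lemma~\ref{lem:key}]
Throughout this proof, $a$ is fixed and $K\to\infty$. An \emph{assignment} $C$ gives each key $F$ a set $C(F)\su[K]$ of size at most $B$.

\begin{claim}\label{claim:compress}
There is a list of $\exp(o(K^3))$ assignments such that, for every profile $\Lambda$, some assignment $C$ in the list has the property that $C(F)$ covers $\Lambda(F)$ for all but $o(K^3)$ keys $F$.
\end{claim}

\begin{claimproof}
Order the keys as $F_1,\dots,F_\kappa$, where $\kappa=\binom K3$. For a set $\cP$ of profiles, a key $F$ and an edge $e$, let $\cP[F,e]=\{\Lambda\in\cP:e\in\Lambda(F)\}$.

We define recursively when $\cP$ \emph{shatters} a set of keys. It shatters the empty set if $\cP\neq\emptyset$. It shatters a non-empty set $\cS$ with first key $F$ if there are $2b$ pairwise disjoint edges $e$ for each of which $\cP[F,e]$ shatters $\cS\setminus\{F\}$. By induction, any set shattered by a subset of $\cP$ is also shattered by $\cP$.

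Suppose that a shattered set $\cS$ contains $b$ keys lying inside a set $R$ of size $3a$, and mark $b$ such keys. Go through $\cS$ in order, at each key choosing one of the $2b$ edges in the definition and restricting the set of profiles accordingly. At a marked key we can choose an edge disjoint from those chosen at earlier marked keys, since these contain at most $2b-2$ indices. At the end some profile remains. Its graphs on the marked keys together contain a matching of size $b$, a contradiction. By Lemma~\ref{lem:box}, every shattered set therefore has fewer than $K^{3-1/a^2}$ keys. So the number of shattered sets is at most $\exp(O(K^{3-1/a^2}\log K))$.

For $1\le i\le\kappa+1$, let $\sigma_i(\cP)$ count the subsets of $\{F_i,\dots,F_\kappa\}$ shattered by $\cP$. Given a profile $\Lambda$, we construct an assignment $C$ one key at a time, while maintaining a set $\cP_i$ of profiles that contains $\Lambda$. Initially, $\cP_1$ is the set of all profiles. At step $i$, write $\sigma=\sigma_i(\cP_i)$, and call an edge $e$ \emph{likely} if
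\[
\sigma_{i+1}(\cP_i[F_i,e])>\Big(1-\frac1{4b}\Big)\sigma.
\]
There are no $2b$ pairwise disjoint likely edges. Otherwise, more than $\sigma/2$ sets $\cS\su\{F_{i+1},\dots,F_\kappa\}$ would be shattered by all the corresponding families $\cP_i[F_i,e]$. Then $\cP_i$ would shatter both $\cS$ and $\cS\cup\{F_i\}$ for each of them, which is more than $\sigma$ sets in total.

Let $C(F_i)$ be the union of a maximal matching of likely edges, chosen by a fixed rule. This set has size at most $B$ and meets every likely edge. If it covers $\Lambda(F_i)$, put $\cP_{i+1}=\cP_i$. Otherwise, choose an edge $e\in\Lambda(F_i)$ disjoint from it, \emph{record} the pair $(F_i,e)$, and put $\cP_{i+1}=\cP_i[F_i,e]$.

The quantity $\sigma_i(\cP_i)$ never increases, and it is always at least $1$ because $\Lambda\in\cP_i$. A recorded edge is not likely, so each record multiplies this quantity by at most $1-1/(4b)$. Hence there are only $O(K^{3-1/a^2}\log K)$ records. The records determine $C$, and there are at most $K^5$ possibilities for each. Thus only $\exp(O(K^{3-1/a^2}\log^2K))$ assignments can arise.
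\end{claimproof}

Take $H$ from Lemma~\ref{lem:dominate} with $\ell=B^3$. Give each key $F$ an independent, uniformly random vertex $\psi(F)$ of $H$, and declare that $F\rhd F'$ if $\psi(F)\to\psi(F')$. If (i) failed for some three keys, then $H$ would have a closed directed walk of length two or three. So (i) always holds.

Fix an assignment $C$ from Claim~\ref{claim:compress}, and say that distinct keys $F,F'$ \emph{conflict} if $F'\su C(F)$ or $F\su C(F')$. There are at most $B^3\kappa$ conflicting pairs. By Tur\'an's theorem, there is a conflict-free family $\cI$ of at least $\kappa/(2B^3+1)$ keys.

Condition on the values of $\psi$ outside $\cI$. For $F\in\cI$, this fixes $\psi(F')$ for every key $F'\su C(F)$ other than $F$, and these values have a common in-neighbour. So $C(F)$ is safe for $F$ with probability at least $1/|V(H)|$, independently for different $F\in\cI$. By Chernoff's inequality, with probability $1-\exp(-\Omega(K^3))$ it is safe for at least $2cK^3$ keys $F\in\cI$, where $c>0$ depends only on $a$.

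By a union bound, some $\psi$ achieves this for all assignments in the list. Given a profile, take its assignment $C$ from Claim~\ref{claim:compress}, and discard from these $2cK^3$ keys the $o(K^3)$ for which $C(F)$ is not a cover. The remaining keys, with $C_F=C(F)$, satisfy (ii).
\end{proof}

With the relation $\rhd$ in hand, we can build the oriented graph.

\begin{proof}[Proof of Theorem~\ref{thm:digraph}]
Fix an integer $s\ge2$ with $6/s<\delta$, and put
\[
a=s^3,\qquad b=s^9,\qquad B=4b,\qquad w=s^4,\qquad \eta=s^{-10},\qquad\gamma=\tfrac14(2B)^{-B}\eta.
\]
Take $c$ from Lemma~\ref{lem:key}, and let $c'=c\gamma/2$. Fix $K>B$ large enough for that lemma to give a relation $\rhd$, and such that
\begin{equation}\label{eq:K}
K^2(B^3+1)+1\le\gamma K^{5/2}\qquad\text{and}\qquad c'\sqrt K\ge60.
\end{equation}
Let $\Omega=[w]^K$. For an index $t$, a set $T\su[K]$ and an edge $e$, define
\[
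S_t=\{\omega\in\Omega:\omega_t=1\},\qquad S_T=\bigcup_{t\in T}S_t,\qquad W_e=\bigcap_{t\in e}S_t.
\]
Under the uniform measure on $\Omega$, the sets $S_t$ are independent and have measure $1/w$.

All of the above depends only on $\delta$, and from now on asymptotic notation refers to $m\to\infty$. Let
\[
V=[m]^\Omega,\qquad M=|V|,\qquad q=\big\lfloor M^{K^{-5/2}}\big\rfloor,
\]
and let $E$ be the oriented graph from Lemma~\ref{lem:gadget}. We construct an oriented graph $D$ on $V$ with a tame colouring by boundedly many colours, such that $\alpha(D)<M^{6/s}$. This suffices: for large $N$ we can choose $m$ with $N\le M\le2N$, and pass to any induced subgraph on $N$ vertices.

For each key $F$, choose a uniformly random function $p_F:V\to\mathbb Z_q$. For each key $F$ and each edge $e$, choose $g_{F,e}:V\to\mathbb Z_q$ uniformly at random among the functions that depend only on the restriction to $S_F\cup W_e$. All these choices are independent. The \emph{$F$-label} of $x\in V$ is
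\[
\lambda_F(x)=\big(x|_{S_F},\ p_F(x),\ (g_{F,e}(x))_e\big).
\]
Apart from its first entry, it consists of at most $K^2$ elements of $\mathbb Z_q$.

A \emph{colour} is a pair $\tau=(F,\Gamma)$, where $F$ is a key and $\Gamma$ is a graph on $[K]$ that has a loop at each element of $F$ and has a cover that is safe for $F$. The number $r$ of colours is at most $K^32^{K^2}$. Write $T(\Gamma)$ for the set of indices at which $\Gamma$ has a loop. Let $\phi_\tau(x)$ be the tuple consisting of
\begin{itemize}
\item the restriction $x|_{S_F}$,
\item the values $g_{F,e}(x)$ for $e\in\Gamma$,
\item the values $g_{F,e}(x)-p_F(x)$ for $e\notin\Gamma$, and
\item the labels $\lambda_{F'}(x)$ for all keys $F'\su T(\Gamma)$ other than $F$.
\end{itemize}
We put an arc $x\to y$ of colour $\tau$ into $D$ if
\[
\phi_\tau(x)=\phi_\tau(y)\qquad\text{and}\qquad p_F(x)\to p_F(y)\text{ in }E,
\]
and we call $F$ the key of this arc.

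\begin{claim}\label{claim:tame}
For every choice of the random functions, $D$ is an oriented graph, each arc has exactly one colour, and the colouring is tame.
\end{claim}

\begin{claimproof}
Let $x\to y$ have colour $(F,\Gamma)$. Since $p_F(x)\ne p_F(y)$, we have
\begin{equation}\label{eq:Gamma}
\Gamma=\{e:g_{F,e}(x)=g_{F,e}(y)\}.
\end{equation}
As $x$ and $y$ agree on $S_F$, this has two consequences.
\begin{itemize}
\item[(A)] If $x$ and $y$ agree on $W_e$, then $e\in\Gamma$.
\item[(B)] If $x$ and $y$ agree on $S_{F'}$ for a key $F'$, then $F'\su T(\Gamma)$. If also $F'\ne F$, then $\lambda_{F'}(x)=\lambda_{F'}(y)$.
\end{itemize}
By (B), no arc between $x$ and $y$, in either direction, has a key other than $F$. Since $E$ is oriented, there is no arc $y\to x$, and by~\eqref{eq:Gamma} the colour of $x\to y$ is unique.

In the situation of (T2), with $\tau=(F,\Gamma)$, all of $x,x',y,y'$ have the same value of $\phi_\tau$. As $E$ has no $4$-cycle, $p_F(x)=p_F(x')$ or $p_F(y)=p_F(y')$. This gives (T2).

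Next we show that the three arcs of a triangle cannot have distinct keys. Suppose they do, and name the keys $F,F',F''$ as in Lemma~\ref{lem:key}(i). Let $(F,\Gamma)$ be the colour of the first arc, and let $C$ be a cover of $\Gamma$ that is safe for $F$. Then $C$ contains neither $F'$ nor $F''$, so we can choose $t\in F'\setminus C$ and $u\in F''\setminus C$, possibly with $t=u$. The ends of the first arc both agree with the third vertex on $S_{F'}\cap S_{F''}\supseteq W_{\{t,u\}}$. By (A), $\{t,u\}$ is an edge of $\Gamma$. It misses $C$, a contradiction.

To prove (T1), let $x\to y$ and $y\to z$ have colours $(F_1,\Gamma_1)$ and $(F_2,\Gamma_2)$, and write $T_i=T(\Gamma_i)$. We show that $x\to z$ if and only if
\begin{equation}\label{eq:rule}
(T_1\su T_2\text{ and }F_2\not\su T_1)\qquad\text{or}\qquad(T_2\su T_1\text{ and }F_1\not\su T_2).
\end{equation}
Under the first alternative, $y$ and $z$ have the same label for every key inside $T_1$. Arcs of colour $(F_1,\Gamma_1)$ are defined in terms of these labels alone, so $x\to z$. The second alternative is symmetric.

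Conversely, suppose that $x\to z$. Two of the three arcs have the same key $F$, so $x,y,z$ all agree on $S_F$. The remaining arc has a different key, because $E$ has no triangle. By (B), its ends have the same $F$-label. It is not the arc $x\to z$, because $E$ has no directed cycle of length two.

Suppose that it is $y\to z$. Then $F=F_1$, and by~\eqref{eq:Gamma} the arc $x\to z$ also has colour $(F_1,\Gamma_1)$. Hence $\lambda_{F'}(y)=\lambda_{F'}(z)$ for every key $F'\su T_1$, including $F'=F$. Since $p_{F_2}(y)\ne p_{F_2}(z)$, this gives $F_2\not\su T_1$. Also, by (B), every key inside $T_1$ lies inside $T_2$, so $T_1\su T_2$. Thus the first alternative in~\eqref{eq:rule} holds. If the remaining arc is $x\to y$, the same argument gives the second.
\end{claimproof}

It remains to bound the acyclic sets. The next definition and claim do not involve the random functions. Call a non-empty set $Y\su V$ \emph{rich} if there is a family $\cF'$ of at least $c'K^3$ keys, and for each $F\in\cF'$ a colour $(F,\Gamma_F)$, such that the following hold with $T_F=T(\Gamma_F)$.
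\begin{itemize}
\item[(R1)] $|T_F|\le B$, and $T_F$ contains no key in $\cF'\setminus\{F\}$.
\item[(R2)] The elements of $Y$ have at most $|Y|M^{-\gamma}$ distinct restrictions to $S_{T_F}$.
\item[(R3)] For every edge $e\notin\Gamma_F$, the elements of $Y$ have pairwise distinct restrictions to $S_F\cup W_e$.
\end{itemize}

\begin{claim}\label{claim:rich}
Every set $Z\su V$ with $|Z|\ge M^{6/s}$ has a rich subset.
\end{claim}

\begin{claimproof}
Take $Z_1\su Z$ and the function $\ent$ from Lemma~\ref{lem:uniform}. Then $\ent(\Omega)\ge6/s-o(1)>5/s$. For each key $F$, define
\[
\Lambda(F)=\{e:\ent(W_e\mid S_F)\le\eta\}.
\]
We check that $\Lambda$ is a profile. Suppose that $|R|\le3a$, and that $e_1,\dots,e_b$ are pairwise disjoint edges, each lying in $\Lambda(F)$ for some key $F\su R$. Then $\ent(W_{e_i}\mid S_R)\le\eta$ for all $i$. The sets $W_{e_i}$ are independent and have measure at least $w^{-2}$, so the complement of their union has measure at most $(1-w^{-2})^b\le\exp(-s)$. This gives the contradiction
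\[
\ent(\Omega)\le\ent(S_R)+b\eta+\exp(-s)\le\frac3s+\frac1s+\exp(-s)<\frac5s.
\]

Apply Lemma~\ref{lem:key}(ii) to obtain $\cF$ and the covers $C_F$, and fix $F\in\cF$. For $0\le i\le B$, let
\[
\eta_i=(2B)^{i-B}\eta\qquad\text{and}\qquad U_i=\{t\in[K]:\ent(S_t\mid S_F)\le\eta_i\}.
\]
Since $C_F$ covers the loops of $\Lambda(F)$, we have $F\su U_0\su\dots\su U_B\su C_F$. As $|C_F|\le B$, there is $i<B$ with $U_i=U_{i+1}$. Let $\Gamma_F$ consist of the loops at the elements of $U_i$, together with all edges of size two that meet $C_F$. Then $C_F$ covers $\Gamma_F$, so $(F,\Gamma_F)$ is a colour. Moreover $T_F=U_i\su C_F$, so (R1) holds for every subfamily of $\cF$.

By subadditivity, $\ent(S_{T_F})\le\ent(S_F)+B\eta_i$. An edge $e\notin\Gamma_F$ is either a loop outside $U_{i+1}$, or is disjoint from $C_F$ and hence not in $\Lambda(F)$. In both cases $\ent(W_e\mid S_F)>\eta_{i+1}=2B\eta_i$. Since $B\eta_i\ge\eta_0=4\gamma$, we obtain
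\[
\ent(S_F\cup W_e)\ge\ent(S_{T_F})+4\gamma\qquad\text{for all }e\notin\Gamma_F.
\]

By the pigeonhole principle, there are $\beta\ge0$ and a family $\cF'\su\cF$ of at least $\gamma|\cF|/2\ge c'K^3$ keys such that $\beta-\gamma\le\ent(S_{T_F})\le\beta$ for all $F\in\cF'$. Each set $S_F\cup W_e$ with $F\in\cF'$ and $e\notin\Gamma_F$ then satisfies $\ent(S_F\cup W_e)\ge\beta+3\gamma$. There is at least one such set, as $K>B$, and so $|Z_1|=M^{\ent(\Omega)}\ge M^{\beta+3\gamma}$.

Keep each element of $Z_1$ independently with probability $M^{\beta+2\gamma}/|Z_1|$. By Lemma~\ref{lem:uniform}, the expected number of pairs of kept elements that agree on one of these boundedly many sets is at most
\[
M^{2\beta+4\gamma}\cdot M^{-\beta-3\gamma+o(1)}=M^{\beta+\gamma+o(1)}.
\]
Delete one element from each such pair. For some outcome, this leaves a set $Y$ with $|Y|\ge M^{\beta+2\gamma}/2$ that satisfies (R3). By Lemma~\ref{lem:uniform} again, its elements have at most $M^{\beta+o(1)}\le|Y|M^{-\gamma}$ distinct restrictions to each $S_{T_F}$, which is (R2).
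\end{claimproof}

\begin{claim}\label{claim:prob}
Each rich set $Y$ is acyclic in $D$ with probability at most $M^{-2|Y|}$.
\end{claim}

\begin{claimproof}
Fix $\cF'$ and colours $\tau_F=(F,\Gamma_F)$ showing that $Y$ is rich. Condition on all the random functions belonging to keys outside $\cF'$. By (R1), for each $F\in\cF'$ the arcs of colour $\tau_F$ now depend only on $p_F$ and the functions $g_{F,e}$. These sets of arcs are therefore independent for different $F\in\cF'$.

Fix $F\in\cF'$ and write $\phi=\phi_{\tau_F}$. By (R3), the values $g_{F,e}(x)$ with $x\in Y$ and $e\notin\Gamma_F$ are independent and uniformly distributed. So subtracting $p_F(x)$ from them gives values that are independent of $p_F$. Consequently, if we also condition on the restriction of $\phi$ to $Y$, then the values $p_F(x)$ with $x\in Y$ remain independent and uniformly distributed.

Partition $Y$ into classes according to the value of $\phi$. This value is determined by the restriction to $S_{T_F}$ and at most $K^2(B^3+1)$ elements of $\mathbb Z_q$. By (R2) and~\eqref{eq:K}, the number of classes is at most
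\[
|Y|M^{-\gamma}q^{K^2(B^3+1)}\le|Y|/q.
\]
If $Y$ spans no directed cycle of colour $\tau_F$, then $p_F$ maps each class into an acyclic set of $E$. There are at most $(2^q)^{|Y|/q}=2^{|Y|}$ ways to choose these acyclic sets, and each has size at most $q^{9/10}$. So this happens with probability at most $2^{|Y|}q^{-|Y|/10}\le q^{-|Y|/20}$.

Multiplying over $F\in\cF'$ and using~\eqref{eq:K}, we find that $Y$ is acyclic with probability at most
\[
q^{-c'K^3|Y|/20}=M^{-(c'\sqrt K/20-o(1))|Y|}\le M^{-2|Y|}.\qedhere
\]
\end{claimproof}

There are at most $M^j$ rich sets of size $j$. By Claim~\ref{claim:prob}, the probability that some rich set is acyclic is at most $\sum_{j\ge1}M^{-j}<1$. Choose the random functions so that none is. Then $\alpha(D)<M^{6/s}$ by Claim~\ref{claim:rich}, and the colouring of $D$ is tame by Claim~\ref{claim:tame}.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:gadget} and~\ref{lem:uniform}}

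\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
On $2q$ vertices, make each ordered pair of distinct vertices an arc independently with probability $q^{-4/5}$. The expected number of cycles of length $2$, $3$ or $4$ in the underlying multigraph is $O(q^{4/5})$. An acyclic set can be ordered so that no arc points backwards. So, for $j=\lceil q^{9/10}\rceil$, the probability that there is an acyclic set of size $j$ is at most
\[
(2q)^j\exp\Big(-q^{-4/5}\binom j2\Big)=o(1).
\]
Hence some outcome has at most $q$ short cycles and no acyclic set of size $j$. Delete a vertex from each short cycle, and then delete further vertices until exactly $q$ remain.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
For $x\in Z$ and $A\su\Omega$, let $n_A(x)$ be the number of elements of $Z$ that agree with $x$ on $A$. Partition $Z$ according to the vector $(\lfloor\log n_A(x)\rfloor)_{A\su\Omega}$. There are at most $(1+\log M)^{2^{|\Omega|}}=M^{o(1)}$ parts. Let $Z_1$ be a largest one, and let $(j_A)$ be its vector.

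The elements of $Z_1$ have at most $|Z|\exp(-j_A)$ distinct restrictions to $A$, and each restriction is shared by at most $\exp(j_A+1)$ of them. Therefore
\[
\log|Z_1|-j_A-1\le\ent(A)\log M\le\log|Z|-j_A.
\]
The two ends differ by $o(\log M)$, and both assertions follow.
\end{proof}

\end{document}
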